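\documentclass[12pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repfamily}{Theorem \ref{thm:family}}
\newtheorem*{repribbon}{Corollary \ref{coro:ribbon}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\pd}{\partial}
\newcommand{\X}{\times}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{A knotted projective plane in $S^4$ with one minimum}
\author{Claude}
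\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a projective plane in the four-sphere that has a single local minimum and is smoothly knotted. Equivalently, it admits a bridge trisection in which one of the three disk systems is a single disk. This answers a question of Meier and Zupan, and it shows that Suzuki's unknotting conjecture for 2--spheres with one minimum does not extend to projective planes. In particular, the unknot bounds a nonstandard ribbon M\"obius band. The surface is the sum of an unknotted projective plane and a Cappell--Shaneson 2--knot. We use a pair of disjoint Klein bottles in a torus bundle to show that the first summand absorbs a minimum of the second, and we detect the knotting with Miyazawa's invariant, as computed by Kang, Park, and Taniguchi.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A knot in $S^3$ with only one local minimum is trivial. It has been asked for fifty years whether the same holds for surfaces in $S^4$. For 2--spheres, this is known as Suzuki's conjecture \cite{suzuki}. The positive evidence comes from 3--dimensional topology: Scharlemann proved that a 2--sphere with four critical points is unknotted \cite{scharlemann}, and Bleiler and Scharlemann proved the same for a projective plane with three critical points \cite{bleiler-scharlemann}.

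Throughout, manifolds and surfaces are smooth. A Morse function on $S^4$ is \emph{standard} if it is equivalent to the usual height function.

\begin{definition}
A closed surface $\K \subset S^4$ \emph{has one minimum} if some standard Morse function on $S^4$ restricts to a Morse function on $\K$ with exactly one critical point of index zero.
\end{definition}

The complement of such a surface has cyclic fundamental group, so the knot group gives no information. The condition arises naturally in the theory of bridge trisections of Meier and Zupan \cite{mz}. A $(b;c_1,c_2,c_3)$--bridge trisection cuts $(S^4,\K)$ into three 4--balls containing $c_1$, $c_2$, and $c_3$ trivial disks, and $\K$ has one minimum precisely when some $c_i$ can be taken to be one (Lemma \ref{lemma:trisect}). Meier and Zupan recall Lawson's theorem that a projective plane with group $\Z_2$ is topologically unknotted \cite{lawson}, and they then pose the following.

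\begin{question}\cite[Question 4.7]{mz}\label{question:mz}
Is there a smoothly knotted surface with a $(b;c_1,1,c_3)$--bridge trisection?
\end{question}

Our main result answers this question with the simplest closed surface other than the sphere.

\begin{theorem}\label{thm:main}
There is a projective plane $\F \subset S^4$ that has one minimum and is smoothly knotted. The surface $\F$ admits a $(b;c_1,1,c_3)$--bridge trisection and is topologically unknotted.
\end{theorem}

Thus, the theorem of Bleiler and Scharlemann fails if one bounds only the number of minima. Recall that a properly embedded surface in $B^4$ is \emph{ribbon} if the radial function has no local maxima on its interior. Turning $\F$ upside down gives the next corollary.

\begin{corollary}\label{coro:ribbon}
The unknot bounds a ribbon M\"obius band $\Mo \subset B^4$ such that $(B^4,\Mo)$ is not diffeomorphic to the pair obtained by pushing a half-twisted band from $S^3$ into $B^4$.
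\end{corollary}

The first surfaces in $S^4$ that are topologically but not smoothly unknotted were the copies of $\#^{10}\RP^2$ found by Finashin, Kreck, and Viro \cite{fkv}. Miyazawa \cite{miyazawa} found projective planes with this property, using an invariant $|\deg|$ from real Seiberg--Witten theory. They have the form $\K \# P$, where $P$ is an unknotted projective plane and $\K$ is a 2--knot with nonabelian group. Such a $\K$ needs at least two minima, and so the evident Morse functions on $\K \# P$ have at least two as well. A knotted 2--sphere with group $\Z$ has recently been announced \cite{openai}. We make no use of that result, and we do not know how many minima that sphere requires.

Our example also has the form $\K \# P$. What is new is a way to cancel a minimum of $\K$ in the presence of $P$. It applies to an infinite family of 2--knots. We write $M(\K)$ for the closed 4--manifold obtained by surgery on a 2--knot $\K$.

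\begin{theorem}\label{thm:family}
For each $n \in \Z$, there are a 2--knot $\K_n \subset S^4$ and an unknotted projective plane $P$ such that
\begin{enumerate}
\item $\K_n \# P$ has one minimum,
\item the Alexander module of $\K_n$ is $\Z[t^{\pm 1}]/(\Delta_n)$, where
\[ \Delta_n(t) = n(t^3+t^2-t-1) + t^2, \]
\item $M(\K_n)$ is a $T^3$--bundle over the circle if $n = \pm 1$.
\end{enumerate}
\end{theorem}

By (3), the knots $\K_{\pm 1}$ are among those of Cappell and Shaneson \cite{cappell-shaneson}. In their work on exotic diffeomorphisms of $S^4$, Kang, Park, and Taniguchi \cite{kpt} showed that a certain Cappell--Shaneson 2--knot has $|\deg| = 3$. We check that their computation applies to one of $\K_{\pm 1}$, and Theorem \ref{thm:main} follows. All of the gauge theory that we use is quoted, and the proof of Theorem \ref{thm:family} uses none.

\begin{remark}
Aitchison and Rubinstein \cite{aitchison-rubinstein} realized many Cappell--Shaneson 2--knots in $S^4$ as unions of ribbon disks, and Gompf \cite{gompf} related different Cappell--Shaneson manifolds by twisting along tori. Our family is also built by a torus twist. The decomposition we use is designed so that one of the two minima of $\K_n$ is bounded by a M\"obius band in $S^3$ that misses the band joining the two minima.
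\end{remark}

Our method needs the summand $P$, and it does not settle Question \ref{question:mz} for orientable surfaces. In particular, it does not settle Suzuki's conjecture. We also prove knottedness for only one member of the family, and we do not control its number of maxima.

\begin{question}
Are infinitely many of the projective planes $\K_n \# P$ smoothly distinct? Is there a knotted projective plane with one minimum and two maxima?
\end{question}

\subsection*{Organization}\ 

In Section \ref{sec:prelims}, we relate minima to bridge trisections, recall two facts about ribbon disks, and state the results we need about Miyazawa's invariant. In Section \ref{sec:cancel}, we give a criterion under which an unknotted projective plane absorbs a minimum. In Section \ref{sec:klein}, we describe a 3--manifold containing two disjoint punctured Klein bottles. In Section \ref{sec:exs}, we use it to construct the knots $\K_n$, and we prove the theorems.

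\section{Preliminary topics}\label{sec:prelims}

We write $\nu(\cdot)$ for an open regular neighborhood and $I$ for $[-1,1]$, and we smooth corners without comment. The two \emph{unknotted projective planes} $P_+$ and $P_-$ are obtained from the two half-twisted M\"obius bands in the equator of $S^4$ by pushing the band into the lower 4--ball and capping it with a trivial disk in the upper 4--ball. They are mirror images of one another. A projective plane is \emph{smoothly knotted} if no diffeomorphism of $S^4$ carries it to $P_+$ or $P_-$.

\subsection{Minima and bridge trisections}\ 

\begin{lemma}\label{lemma:trisect}
A surface $\K \subset S^4$ has one minimum if and only if it admits a $(b;c_1,1,c_3)$--bridge trisection.
\end{lemma}

\begin{proof}
Suppose that $\K$ has one minimum. After the critical points are ordered by index \cite{kss}, the surface is described by a banded link $(L,\upsilon)$ in which $L$ has one component. The proof of \cite[Theorem 1.3]{mz} converts a banded link into a bridge trisection whose first disk system has one disk for each component of $L$. We then permute the three sectors cyclically. The converse is \cite[Lemma 3.3 and Remark 3.4]{mz}.
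\end{proof}

\subsection{Ribbon disks and handles}\label{subsec:ribbon}\ 

Let $W = W_1 \natural W_2$, where each $W_i$ is a copy of $S^1 \X B^3$. Let $\mu_i \subset \pd W$ be a curve $S^1 \X \{\text{pt}\}$ in the $i$th summand, with any framing. Attaching 2--handles $h_1$ and $h_2$ along $\mu_1$ and $\mu_2$ yields $B^4$. The cocores $D_1$ and $D_2$ of these handles form a trivial disk system, bounded by an unlink $L_1 \cup L_2$.

Now let $\beta \subset \pd W$ be an arc from $\mu_1$ to $\mu_2$, and let $R$ be a framed knot obtained by sliding $\mu_2$ over $\mu_1$ along $\beta$. If $h_R$ is a 2--handle attached along $R$, then the slide gives a diffeomorphism
\begin{equation}\label{eq:slide}
(W \cup h_1 \cup h_R,\ \text{cocore of } h_1) \cong (B^4, D_\beta),
\end{equation}
where $D_\beta$ is a ribbon disk obtained by joining $D_1$ to $D_2$ with a band whose core is $\beta$. Indeed, $W \cup h_R$ is the usual handle decomposition of the exterior of $D_\beta$, and $\mu_1$ is a meridian \cite[Section 6.2]{gompf-stipsicz}.

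The next lemma is a well-known consequence of Property R; compare \cite[Section 8]{gst}.

\begin{lemma}\label{lemma:top}
Suppose that a closed 4--manifold is expressed as
\[ \Sigma = (B^4 \cup h_\lambda) \cup (S^1 \X B^3), \]
where $h_\lambda$ is a 2--handle attached along a framed knot $\lambda$. Let $S \subset B^4$ be a ribbon surface with one minimum whose boundary is a knot $J$ disjoint from $\lambda$, and suppose that $J$ bounds an embedded disk $\Delta$ in $\pd(B^4 \cup h_\lambda)$. Then $\Sigma \cong S^4$, and $S \cup \Delta$ has one minimum.
\end{lemma}

\begin{proof}
Surgery on $\lambda$ yields $S^1 \X S^2$, so $\lambda$ is a 0--framed unknot by Gabai's theorem \cite{gabai}. We may therefore embed $B^4 \cup h_\lambda$ in $S^4$ as the lower 4--ball together with a neighborhood of a trivial disk $D_\lambda$ in the upper 4--ball. The complement is $S^1 \X B^3$, and the embedding extends to a diffeomorphism $\Sigma \cong S^4$ by \cite{laudenbach-poenaru}.

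Isotope $\Delta$, fixing $J$, so that it meets the surgery solid torus in $k$ meridian disks. These are parallel copies of $D_\lambda$, and each contributes a single maximum. The rest of $\Delta$ is a connected planar surface $\Pi \subset S^3$. Insert a collar $S^3 \X [0,1]$ between the two 4--balls, and replace $\Pi$ with the graph of a Morse function $\Pi \to [0,1]$ that takes $J$ to $0$ and the other $k$ boundary components to $1$. Since $\Pi$ is connected, this function may be chosen to have no interior local minima. The only minimum of the resulting surface is that of $S$.
\end{proof}

\subsection{Miyazawa's invariant}\ 

Miyazawa's invariant $|\deg|$ is the absolute value of the degree of the real Bauer--Furuta map of the branched double cover. It is defined for 2--knots in the oriented 4--sphere. It is also defined for projective planes, in which case $S^4$ is oriented so that the branched double cover is negative definite. We will use only the following properties.

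\begin{theorem}\label{thm:degree}
The invariant $|\deg|$ satisfies the following.
\begin{enumerate}
\item \cite{miyazawa} It is an invariant of the oriented diffeomorphism type of the pair. If $P$ is an unknotted projective plane and $\K$ is a 2--knot, then $|\deg(P)| = 1$ and $|\deg(\K \# P)| = |\deg(\K)|$.
\item \cite[Proposition 7.3]{mpt} For a 2--knot $\K$, the number $|\deg(\K)|$ is determined by the oriented manifold $M(\K)$.
\item \cite{kpt} There is a 2--knot $\K \subset S^4$ with $|\deg(\K)| = 3$ such that $M(\K)$ is the mapping torus $T_A$ of a matrix $A \in SL_3(\Z)$ acting on $T^3$, where $|\det(A-\mathrm{id})| = |\det(A+\mathrm{id})| = 1$.
\end{enumerate}
\end{theorem}

There are only two mapping tori of this kind.

\begin{lemma}\label{lemma:matrices}
Let $A \in SL_3(\Z)$ satisfy $|\det(A-\mathrm{id})| = |\det(A+\mathrm{id})| = 1$. Then the characteristic polynomial of $A$ or of $A^{-1}$ is
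\[ t^3+2t^2-t-1 \qquad \text{or} \qquad t^3-t-1. \]
This polynomial determines $T_A$ up to diffeomorphism, and $T_A$ admits an orientation-reversing diffeomorphism.
\end{lemma}

\begin{proof}
Write the characteristic polynomial as $t^3 - at^2 + bt - 1$. Evaluating at $\pm 1$ gives $b-a = \pm 1$ and $a+b+2 = \pm 1$, so $\{a,b\}$ is $\{-2,-1\}$ or $\{0,-1\}$. Inverting $A$ exchanges $a$ and $b$ and does not change $T_A$. This proves the first claim.

The two polynomials have discriminants $49$ and $-23$. In each case a root generates the full ring of integers of its cubic field, and the Minkowski bound is less than two, so the class number is one. By the Latimer--MacDuffee correspondence \cite{latimer-macduffee}, each polynomial belongs to a single conjugacy class in $GL_3(\Z)$. Finally, applying $-\mathrm{id}$ to every fiber reverses the orientation of $T_A$.
\end{proof}

\section{Absorbing a minimum}\label{sec:cancel}

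In this section, we keep the notation of Subsection \ref{subsec:ribbon}. The disk $D_\beta$ has two minima. If $L_1$ bounds a disk in $S^3$ that misses $L_2$ and the band, then one minimum can be canceled. We observe that after summing with an unknotted projective plane, a M\"obius band is as good as a disk.

\begin{proposition}\label{prop:absorb}
Suppose that $\pd W$ contains an embedded Klein bottle $G$ such that
\begin{enumerate}
\item $G$ lies in the summand $\pd W_1$, away from the 3--ball along which the boundary-connected sum is taken,
\item $\mu_1$ is a one-sided curve in $G$, and its framing pushoff meets $G$ transversely in one point, and
\item $\beta$ meets $G$ only in its endpoint on $\mu_1$, where it is transverse to $G$.
\end{enumerate}
Then, for some $P \in \{P_+,P_-\}$, the M\"obius band $D_\beta \# P$ is isotopic rel boundary in $B^4$ to a ribbon surface with one minimum and one saddle.
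\end{proposition}

\begin{proof}
The 3--sphere $\pd B^4$ is the result of surgery on $\mu_1 \cup \mu_2$, and $L_i$ is the core of the $i$th surgery solid torus. Since $\mu_1$ is one-sided, $G \setminus \nu(\mu_1)$ is a M\"obius band. By (2), its boundary meets the meridian of $L_1$ once. Thus, it extends across the solid torus to an embedded M\"obius band $\Mo \subset S^3$ with $\pd \Mo = L_1$.

The boundary of a M\"obius band is a $(2,q)$--cable of its core. Since $L_1$ is unknotted, the core of $\Mo$ is unknotted and $q = \pm 1$. In other words, $\Mo$ is a half-twisted band, and the result of pushing $\Mo$ into $B^4$ is isotopic rel boundary to $D_1 \# P$ for one choice of $P$. By (1), this isotopy may be carried out in the 4--ball $W_1 \cup h_1$, which is disjoint from $D_2$. We regard the band along $\beta$ as attached in a collar outside $B^4$, so it is not disturbed. It follows that $D_\beta \# P$ is obtained by joining $D_2$ to the pushed-in copy of $\Mo$ with this band.

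By (3), a sufficiently thin band along $\beta$ meets $\Mo$ only in its attaching arc. Hence the union $\Mo'$ of $\Mo$ and the band is an embedded M\"obius band in $S^3$, and it meets $L_2$ in a single arc of its boundary. Relative to this arc, $\Mo'$ consists of a collar and one 1--handle. Therefore, $D_\beta \# P$, which is the result of pushing $D_2 \cup \Mo'$ into the ball, is built from the trivial disk $D_2$ by attaching a single band.
\end{proof}

\section{A 3--manifold with two Klein bottles}\label{sec:klein}

Give $T^2 = \R^2/\Z^2$ the coordinates $(p,q)$, and consider the orientable torus bundle
\[ Y = T^2 \X [0,1] \,\big/\, (p,q,1) \sim (\psi(p,q),0), \qquad \psi(p,q) = (q-p,\,-q). \]
We let $s$ denote the third coordinate. The sets
\[ G_0 = \{q=0\} \qquad \text{and} \qquad G_{1/2} = \{q = 1/2\} \]
are disjoint Klein bottles in $Y$. Each is met transversely in one point by the curve $e = \{p = 0,\ s=0\}$.

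Near the fiber $\{s=0\}$, we extend the coordinates $(p,q,s)$ to small negative values of $s$. For a small $\eps > 0$, we let $\nu(e) = \{p^2+s^2 < \eps^2\}$ in these coordinates, and we define
\[ Q = Y \setminus \nu(e). \]
The torus $\pd Q$ is the product of the $q$--circle and a meridian $\gamma$ of $e$.

Choose a smooth nondecreasing function $f \colon [0,1] \to [0,1/2]$ that is equal to $0$ on $[0,2\eps]$ and to $1/2$ on $[1-2\eps,1]$, and let
\[ \phi(p,q,s) = (p+f(s),\ q+1/2,\ s). \]
Since $\psi(1/2,1/2) = (0,1/2)$ in $T^2$, this is a well-defined diffeomorphism of $Y$. It exchanges the two Klein bottles. For $|s| \leq 2\eps$ it is a half rotation of the $q$--circle, so it restricts to a diffeomorphism of $Q$. We will use two closed curves and two arcs in $Q$:
\begin{align*}
\mu_1 &= \{p=1/2,\ q=0\}, & \tau &= \{p=0,\ q=0,\ \eps \leq s \leq 1-\eps\},\\
\mu_2 &= \phi(\mu_1), & \sigma &= \{q=0,\ s=0,\ \eps \leq p \leq 1/2\}.
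\end{align*}
The arc $\tau$ is properly embedded, and $\sigma$ joins $\pd Q$ to $\mu_1$. The curve $\mu_2$ lies in $G_{1/2}$, while $\mu_1$, $\tau$, and $\sigma$ lie in $G_0$. The next two lemmas give two ways of building $Q$ from a genus two handlebody and a 2--handle.

\begin{lemma}\label{lemma:U}
The manifold $U = Q \setminus \nu(\tau)$ is a boundary-connected sum $V_1 \natural V_2$ of solid tori with cores $\mu_1$ and $\mu_2$. The surface $\Mo_0 = G_0 \cap U$ is a properly embedded M\"obius band with core $\mu_1$, and it lies in $V_1$, away from the summing disk.
\end{lemma}

\begin{proof}
The Klein bottle $G_0$ is the mapping torus of $p \mapsto -p$. We obtain $\Mo_0$ from it by removing a neighborhood of the one-sided curve $\{p=0\}$, so $\Mo_0$ is a M\"obius band with core $\mu_1$.

Cut $Y$ along $G_0$, so that $q \in [0,1]$, and replace $p$ with the coordinate $r = p - sq \in \R/\Z$. The gluing becomes
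\[ (r,q,1) \sim (-r,\,1-q,\,0). \]
This exhibits the cut-open manifold as an interval bundle over $G_{1/2}$, in which $e$ is the fiber $\{r=s=0\}$. Consider the rectangle $E = \{r=0\}$. Its sides $\{s=0\}$ and $\{s=1\}$ lie on $e$, and its side $\{q=0\}$ runs along $\tau$. Its side $\{q=1\}$ is the arc $\{p=s\}$ in $G_0$, which crosses $\Mo_0$ once. Hence $E \cap U$ is a disk whose boundary consists of a spanning arc of $\Mo_0$ and an arc in $\pd U$.

Let $V_1$ be a closed regular neighborhood of $\Mo_0 \cup (E \cap U)$ in $U$. This is a solid torus with core $\mu_1$. Its frontier is a disk, since it is obtained by boundary-compressing the annulus frontier of $\nu(\Mo_0)$ along $E$. The complement $V_2$ of $V_1$ is a slightly shrunken copy of the region $\{0<r<1,\ 0<q<1\}$, which is a disk bundle over the $s$--circle. Along $\mu_2$ we have $q=1/2$ and $r = 1/2 + f(s) - s/2 \in (0,1)$. Thus, $\mu_2$ is a section of this bundle, and so it is a core of the solid torus $V_2$.
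\end{proof}

For a small $\eta>0$, let $\mu^+$ and $\mu^-$ be the pushoffs of $\mu_1$ given by
\[ (p,q) = (1/2,0) \pm \eta\,(1-4s,\ 2-4s), \qquad 0 \leq s \leq 1. \]
These curves are closed because $\psi(-3,-2) = (1,2)$. They define the same framing of $\mu_1$, which we use from now on. Note that $\mu^+$ meets $G_0$ transversely in a single point, at $s=1/2$.

\begin{lemma}\label{lemma:Uprime}
The manifold $Q \setminus \nu(\mu_1 \cup \sigma)$ is a genus two handlebody, and $\mu^+$ meets one of its meridian disks transversely in a single point.
\end{lemma}

\begin{proof}
We take all neighborhoods to be thin compared with $\eta$. Let $A'$ be the annulus $\{s=0,\ \eps \leq p \leq 1/2\}$, in which $\sigma$ is a spanning arc. The part of $A'$ in $Q \setminus \nu(\mu_1 \cup \sigma)$ is a disk that meets the boundary of this manifold in a single arc and misses $\mu^+$. Removing a neighborhood of this disk changes neither the manifold nor the curve, so we may work instead with $H = Q \setminus \nu(\mu_1 \cup A')$.

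The fiber $\{s=0\}$ meets $H$ in an annulus $A$, contained in $\{1/2<p<1\}$. Cutting $H$ along $A$ gives $T^\circ \X [0,1]$, where $T^\circ$ is the torus punctured at $(1/2,0)$. The two copies of $A$ lie in
\[ \{1/2<p<1\} \X \{0\} \qquad \text{and} \qquad \{1/2<q-p<1\} \X \{1\}. \]
Let $a \subset T^\circ$ be the properly embedded arc $\{q-p = 1/2\}$. The disk $a \X [0,1]$ meets the first copy of $A$ in one spanning arc and misses the second. It is therefore a boundary-compressing disk for $A$ in $H$. Let $C$ be the disk that results from the compression.

Cutting $H$ along both $A$ and $C$ leaves two solid tori: the product of $[0,1]$ with the annulus $T^\circ \setminus \nu(a)$, and a neighborhood of $A \cup (a \X [0,1])$. The annulus $A$ is longitudinal in the latter, so regluing along $A$ produces a single solid torus. Thus, $H$ is a genus two handlebody with meridian disk $C$.

Finally, $\mu^+$ passes through $A$ exactly once. It misses $a \X [0,1]$, since $q-p \equiv 1/2+\eta$ at each of its points. Hence it meets $C$ exactly once.
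\end{proof}

\section{Knotted examples}\label{sec:exs}

\subsection{A family of 2--knots}\label{subsec:family}\ 

Let $N = Q \X I$. Its boundary is the union of $Q_- = Q \X \{-1\}$, the collar $\pd Q \X I$, and $Q_+ = Q \X \{1\}$. For $n \in \Z$, we define a diffeomorphism $\Phi_n$ of $\pd N$ as follows:
\begin{enumerate}
\item On $Q_-$, it is the identity.
\item On $Q_+$, it is $\phi$.
\item On each torus $\pd Q \X \{u\}$, it is a translation. As $u$ runs from $-1$ to $1$, the translation varies at constant speed, increasing $q$ by $1/2$ while turning $n$ times in the direction of $\gamma$.
\end{enumerate}
Let $N'$ be a second copy of $N$, and glue $\pd N'$ to $\pd N$ by $\Phi_n$ to form the closed orientable 4--manifold
\[ X_n = N \cup_{\Phi_n} N'. \]

From now on, we regard the framed curve $\mu_1$ as lying in $Q_-$ and the curve $\mu_2$ as lying in $Q_+$. Attach 2--handles $h_1$ and $h_1'$ along $\mu_1$ to $N$ and $N'$, respectively. Since $\Phi_n$ is the identity near $\mu_1$, we may still glue, and we obtain
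\[ \Sigma_n = (N \cup h_1) \cup (N' \cup h_1'). \]
Let $\K_n \subset \Sigma_n$ be the union of the cocores of $h_1$ and $h_1'$. This is a 2--sphere with neighborhood $h_1 \cup h_1' \cong S^2 \X D^2$, and surgery on it returns $X_n$.

\begin{proposition}\label{prop:onemin}
The manifold $\Sigma_n$ is diffeomorphic to $S^4$, and $\K_n \# P$ has one minimum for some $P \in \{P_+,P_-\}$.
\end{proposition}

\begin{proof}
We decompose $N$ using Lemma \ref{lemma:U} and $N'$ using Lemma \ref{lemma:Uprime}.

First, $N$ is obtained from $W = U \X I$ by attaching a 2--handle $h_\lambda$ with cocore $\tau \X I$. By Lemma \ref{lemma:U}, we have $W = W_1 \natural W_2$ with $W_i = V_i \X I$, and $\mu_i$ is a curve $S^1 \X \{\text{pt}\}$ in $\pd W_i$. This is the setting of Subsection \ref{subsec:ribbon}.

Next, let $\tau' \subset Q$ be a properly embedded arc that runs from $\pd Q$ alongside $\sigma$, once around $\mu^-$, and back alongside $\sigma$. A regular neighborhood of $\pd Q \cup \tau'$ is a regular neighborhood of the union of $\pd Q$, $\mu^-$, and a parallel copy of $\sigma$. A small isotopy carries the pair $(\mu^-,\mu_1)$ to $(\mu_1,\mu^+)$. Thus, by Lemma \ref{lemma:Uprime}, the manifold $U' = Q \setminus \nu(\tau')$ is a genus two handlebody in which $\mu_1$ meets a meridian disk once. The manifold $N'$ is obtained from $W' = U' \X I$ by attaching a 2--handle with cocore $\tau' \X I$.

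Turn this last handle upside down, so that it becomes a 2--handle $h_R$ attached to $N$ along
\[ R = \Phi_n\big(\pd(\tau' \X I)\big). \]
The curve $\pd(\tau' \X I)$ is a band sum of the copies of $\mu^-$ in $Q_-$ and $Q_+$. After a small isotopy carrying $\phi(\mu^-)$ to $\mu_2$, the curve $R$ is therefore a band sum of $\mu_2$ and the framing pushoff $\mu^-$ of $\mu_1$. The band follows the arc $\beta$ that
\begin{itemize}
\item runs from $\mu_1$ to $\pd Q_-$ along $\sigma$,
\item crosses $\pd Q \X I$ with $q$ increasing from $0$ to $1/2$, turning $n$ times around $\gamma$, and
\item runs from $\pd Q_+$ to $\mu_2$ along $\phi(\sigma) \subset G_{1/2}$.
\end{itemize}
For a suitable framing of $\mu_2$, the framed knot $R$ is the result of sliding $\mu_2$ over $\mu_1$ along $\beta$. The set $\mu_1 \cup \beta \cup \mu_2$ is disjoint from $\tau \X I$, so it lies in $\pd W$, and $h_\lambda$ may be attached last. We have
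\[ \Sigma_n = \big( (W \cup h_1 \cup h_R) \cup h_\lambda \big) \cup (W' \cup h_1'). \]

By \eqref{eq:slide}, the manifold $W \cup h_1 \cup h_R$ is a 4--ball, and it meets $\K_n$ in the ribbon disk $D_\beta$. Let $J = \pd D_\beta$. On the other side, $\mu_1$ meets the belt sphere of a 1--handle of $W'$ once, so $h_1'$ cancels this 1--handle. It follows that $W' \cup h_1' \cong S^1 \X B^3$, and that the cocore of $h_1'$ is isotopic rel $J$ to a disk $\Delta$ in the boundary. Thus, $\K_n$ is isotopic to $D_\beta \cup \Delta$.

Now consider the Klein bottle
\[ G = \pd(\Mo_0 \X I) \subset \pd W. \]
We verify the hypotheses of Proposition \ref{prop:absorb}. Condition (1) follows from Lemma \ref{lemma:U}. Condition (2) holds because $\mu_1$ is the core of $\Mo_0 \X \{-1\}$ and $\mu^+$ meets $G_0$ once. For condition (3), note that $q=0$ at every point of $G$, whereas $0<q\leq 1/2$ at every point of $\beta$ beyond its initial segment $\sigma$. Pushing this segment slightly to the side $q>0$, with its endpoint on $\mu_1$ fixed, removes all other intersections with $G$.

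By Proposition \ref{prop:absorb}, the surface $D_\beta \# P$ is isotopic rel $J$ to a ribbon surface $S$ with one minimum. By Lemma \ref{lemma:top}, we conclude that $\Sigma_n \cong S^4$ and that $\K_n \# P = S \cup \Delta$ has one minimum.
\end{proof}

\subsection{The surgered manifolds}\ 

We now know that $\K_n$ is a 2--knot in $S^4$ with $M(\K_n) = X_n$. It remains to identify this manifold.

\begin{lemma}\label{lemma:alexander}
For a suitable orientation of $\gamma$, the Alexander module of $\K_n$ is $\Z[t^{\pm 1}]/(\Delta_n)$ for every $n$.
\end{lemma}

\begin{proof}
The manifold $X_n$ is obtained from $N \simeq Q$ by attaching $h_R$ and handles of higher index. The curve $R$ travels along $\mu_1$ and $\mu_2$ in opposite directions, so the class of $s \colon Q \to S^1$ extends over $X_n$, where it generates $H^1(X_n;\Z) \cong \Z$. The Alexander module is thus the quotient of $H_1(\widetilde Q)$ by the class of a lift of $R$, where $\widetilde Q$ is the infinite cyclic cover determined by $s$. Let $t$ be the deck transformation that increases $s$ by one.

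Up to homotopy, $\widetilde Q$ is a chain of pieces $T^2 \X [i,i+1]$, glued along annuli parallel to the lifts of $e$. We also write $e$ for the class of the core of the annulus at level zero. In $H_1(T^2 \X [0,1]) = \Z^2$, we have
\[ e = (0,1) \qquad \text{and} \qquad te = \psi^{-1}(0,1) = (-1,-1). \]
These two classes form a basis, so $H_1(\widetilde Q)$ is the free $\Z[t^{\pm 1}]$--module generated by $e$.

The meridian $\gamma$ at level zero is the difference of the $p$--circles just below and just above that level. The upper circle represents $(1,0) = -(1+t)e$. In the coordinates of the piece $T^2 \X [-1,0]$, the lower circle is $\psi^{-1}(1,0) = (-1,0)$, so it represents $t^{-1}(1+t)e$. We orient $\gamma$ so that
\[ \gamma = (t+2+t^{-1})\,e. \]

A lift of $R$, projected to $\widetilde Q$, is homotopic to the loop that follows $\beta$ at level zero, rises along $\mu_2$, returns along $t\beta$, and descends along $\mu_1$. If $n=0$, then $\beta$ is homotopic within the level annulus to a segment with displacement $(0,1/2)$. The loop then lies in $T^2 \X [0,1]$, and its class is
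\[ (0,1/2) + (1/2,0) - \psi^{-1}(0,1/2) = (1,1) = -te, \]
since $\psi^{-1}(0,1/2) = (-1/2,-1/2)$. In general, $\beta$ contains $n$ additional copies of $\gamma$. The class of the lift is therefore
\[ \big( -t + n(1-t)(t+2+t^{-1}) \big)\, e = -t^{-1}\Delta_n(t)\, e. \qedhere \]
\end{proof}

\begin{lemma}\label{lemma:bundle}
If $n = \pm 1$, then $X_n$ is a $T^3$--bundle over the circle.
\end{lemma}

\begin{proof}
Cut $Q$ along the two tori $\{s = \pm 2\eps\}$. One piece is $Q_1 = T^2 \X [2\eps,1-2\eps]$. The other is $Q_0 = S^1 \X Z$, where $S^1$ is the $q$--circle and $Z$ is a pair of pants with $\gamma$ as one of its boundary components. The map $\Phi_n$ respects this decomposition, so $X_n$ is the union of two corresponding pieces, meeting along two 3--tori. It suffices to show that each piece is $T^3 \X I$.

The piece over $Q_1$ is the mapping torus of $\phi|_{Q_1}$. This map is isotopic to the identity through maps that translate each fiber, so the piece is $T^3 \X I$.

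Over $Q_0$, the rotations of the $q$--circle that appear in $\Phi_n$ extend over $Q_0 \X I$, and we may discard them. The piece over $Q_0$ is then $S^1 \X Y_n$, where $Y_n$ is formed by gluing two copies of $Z \X I$ by the identity on $Z \X \pd I$ and by an $n$--fold Dehn twist on $\gamma \X I$. Equivalently, $Y_n$ is the Dehn filling of $Z \X S^1$ along the slope $\theta \pm n\gamma$ on $\gamma \X S^1$, where $\theta = \{\text{pt}\} \X S^1$. For $n = \pm 1$, this slope meets $\theta$ once. The circle fibration then extends over the filling with no exceptional fiber, and $Y_n$ is an orientable circle bundle over an annulus. Hence $Y_n \cong T^2 \X I$, as required.
\end{proof}

\begin{repfamily}
For each $n \in \Z$, there are a 2--knot $\K_n \subset S^4$ and an unknotted projective plane $P$ such that $\K_n \# P$ has one minimum and the Alexander module of $\K_n$ is $\Z[t^{\pm 1}]/(\Delta_n)$. If $n = \pm 1$, then $M(\K_n)$ is a $T^3$--bundle over the circle.
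\end{repfamily}

\begin{proof}
Combine Proposition \ref{prop:onemin} with Lemmas \ref{lemma:alexander} and \ref{lemma:bundle}.
\end{proof}

\subsection{The knotted projective plane}\ 

\begin{repmain}
There is a projective plane $\F \subset S^4$ that has one minimum and is smoothly knotted. The surface $\F$ admits a $(b;c_1,1,c_3)$--bridge trisection and is topologically unknotted.
\end{repmain}

\begin{proof}
By Theorem \ref{thm:family}, the manifolds $M(\K_1)$ and $M(\K_{-1})$ are $T^3$--bundles over the circle. Every diffeomorphism of $T^3$ is isotopic to a linear one, and the Alexander module is the first homology of the fiber. Hence these manifolds are the mapping tori of matrices with characteristic polynomials
\[ \Delta_1(t) = t^3+2t^2-t-1 \qquad \text{and} \qquad -\Delta_{-1}(t) = t^3-t-1. \]
Let $T_A$ be the manifold in Theorem \ref{thm:degree}(3). By Lemma \ref{lemma:matrices}, there is an $n \in \{1,-1\}$ such that $M(\K_n)$, with either orientation, is diffeomorphic to $T_A$. By Theorem \ref{thm:degree}(2), we have $|\deg(\K_n)| = 3$ for either orientation of $S^4$.

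Let $P$ be the unknotted projective plane provided by Theorem \ref{thm:family}, and let $\F = \K_n \# P$. Then $\F$ has one minimum, and by Theorem \ref{thm:degree}(1),
\[ |\deg(\F)| = 3 \neq 1 = |\deg(P_\pm)|. \]
Thus, $\F$ is smoothly knotted. It admits a $(b;c_1,1,c_3)$--bridge trisection by Lemma \ref{lemma:trisect}. Its group is generated by a single meridian and so is equal to $H_1(S^4 \setminus \F) \cong \Z_2$. Therefore, $\F$ is topologically unknotted by Lawson's theorem \cite{lawson}; see also \cite{cop}.
\end{proof}

\begin{repribbon}
The unknot bounds a ribbon M\"obius band $\Mo \subset B^4$ such that $(B^4,\Mo)$ is not diffeomorphic to the pair obtained by pushing a half-twisted band from $S^3$ into $B^4$.
\end{repribbon}

\begin{proof}
Cut $(S^4,\F)$ along a level just above the minimum of $\F$. The lower piece is a trivial disk in a 4--ball. The upper piece is a M\"obius band $\Mo$ in a 4--ball, with unknotted boundary and no local minima, so it is ribbon when viewed from the top of $S^4$. Suppose that this pair were standard. A trivial disk is determined up to isotopy by its boundary \cite[Section 2.2]{mz}, so $\F$ would be unknotted, contradicting Theorem \ref{thm:main}.
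\end{proof}

\end{document}
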